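# A commutative radical Banach algebra with no non-trivial closed ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite-dimensional commutative Banach algebra in which every non-zero principal ideal is dense. It is singly generated and topologically nilpotent. This solves the closed ideal problem for commutative Banach algebras and shows that topologically simple radical Banach algebras exist. As a consequence, there are topologically simple, topologically nilpotent Banach Lie algebras.

## 1. Introduction

All Banach algebras are complex. An associative or Lie Banach algebra is *topologically simple* if its product is non-zero and it has no closed ideals other than $0$ and itself.

The theory of topological radicals, begun by Dixon [5] and carried over to Banach Lie algebras by Kissin, Shulman and Turovskii [8], studies an algebra by splitting it along closed ideals. In finite dimensions, the theorems of Wedderburn and Engel show that an algebra consisting of nilpotent (respectively, ad-nilpotent) elements is never simple. The corresponding questions for Banach algebras are long-standing.

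1. Is there a topologically simple radical Banach algebra?
2. (*The closed ideal problem.*) Is there a topologically simple commutative Banach algebra other than $\mathbb C$?

The kernel of a character is a closed ideal, so an example for the second question is also an example for the first. See Dales [4, Question 2.2.A], Esterle [7] and, for a recent statement that the first question is open, [14]. Cusack [3] showed that several problems of automatic continuity would have positive solutions if no such algebras existed.

**Previous results.**

- By Lomonosov's theorem [9], an example for the second question has no non-zero compact multiplication operator. An example for the first has no non-zero compact element [12, Theorem 5.19].
- Atzmon [1] constructed a commutative example among complete locally convex algebras. In pure algebra, Smoktunowicz [13] constructed a simple nil ring.
- Enflo [6] constructed an operator on a Banach space without non-trivial closed invariant subspaces, and Read [10] constructed a quasinilpotent one. Recent preprints give such operators on Hilbert space; see [15] and its references. These examples provide topologically irreducible *modules*. The closed ideal problem requires the module to be the algebra itself.
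- Shkarin [11] constructed a radical Banach algebra in which the scalar multiples of the powers of one element are dense.

To my knowledge both questions have remained open, the first even without commutativity. We answer both affirmatively.

**Theorem A.** *There are a non-zero commutative Banach algebra $A$ and an element $t\in A$ such that:*

1. *$xA$ is dense in $A$ for every non-zero $x\in A$;*
2. *$A$ is topologically nilpotent, that is, $\sup\{\|x_1\cdots x_n\|^{1/n}:\|x_i\|\le1\}\to0$;*
3. *the set $\{ct^d:c>0,\ d\ge1\}$ is dense in $A$.*

By (1), $A$ is a topologically simple integral domain. By (2) it is radical, and hence it is infinite-dimensional. By (3), a closed subspace invariant under multiplication by $t$ is an ideal, so Theorem A also contains the existence theorems of Enflo and Read.

**Theorem B.** *Let $\mathfrak g$ be a finite-dimensional simple complex Lie algebra. The infinite-dimensional Banach Lie algebra $\mathcal L=\mathfrak g\otimes A$ is topologically simple, satisfies every polynomial identity of $\mathfrak g$, and is topologically nilpotent:*
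$$\sup\{\|\operatorname{ad}z_1\cdots\operatorname{ad}z_n\|^{1/n}:\|z_i\|\le1\}\to0 .$$

**The method.** It suffices to arrange that $\operatorname{dist}(b,xA)\le3$ for every $x\ne0$ and every $b$ in a dense subalgebra. We build a chain of polynomial algebras in infinitely many variables. At a typical stage we adjoin the quotients $(e_n-b)/x_n$, where the $e_n$ are unused variables of norm at most $1$ and the $x_n$ run through a whole ball.

The danger is that the norm collapses to zero. This does not happen if the $x_n$ stay uniformly away from zero after the substitution $e_n\mapsto b$. The main new point, Lemma 4.2, secures this by measuring the ball in an equivalent norm adapted to $b$.

Two ingredients come from Enflo [6]: using one bound for the multipliers belonging to a whole ball, and the product inequality of Lemma 2.1. The even stages, needed only for (3), adapt Shkarin's idea [11] of forcing density of the scaled powers of $t$ while keeping its norm above $1/2$. The proof of Theorem A is self-contained.

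## 2. Three inequalities for polynomials

Let $\mathcal P=\mathbb C[X_0,X_1,\dots]$. For $f=\sum c_\alpha X^\alpha$ put
$$|f|=\sum|c_\alpha|,\qquad |f|^*=\sum2^{\deg\alpha}|c_\alpha|,$$
where $\deg\alpha=\sum\alpha_n$. Both norms are submultiplicative. Let $T_Nf$ be the part of $f$ of degree at most $N$. Then
$$|f-T_Nf|\le2^{-N}|f|^*.\tag{2.1}$$

A *substitution* is a unital endomorphism $\varphi$ of $\mathcal P$ sending each variable to a polynomial without constant term. It satisfies $T_N\varphi=T_N\varphi T_N$. Hence, if $C\ge1$ and $|\varphi X_n|\le C$ for all $n$, then
$$|T_N\varphi f|\le C^N|T_Nf|.\tag{2.2}$$
Contractivity of a substitution, with either norm on either side, can be checked on the variables.

The first lemma is due to Enflo [6]; see also [2]. Its point is that the constants do not depend on the number of variables. We include a short proof.

**Lemma 2.1.**

(a) *For all $p,q\ge0$ there is $c(p,q)>0$ such that $|PQ|\ge c(p,q)|P||Q|$ whenever $P,Q$ are homogeneous of degrees $p,q$.*

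(b) *For every $\delta>0$ there is $\delta'>0$ such that $|fg|\ge\delta'$ whenever $|f|^*,|g|^*\le1$ and $|f|,|g|\ge\delta$.*

(c) *For all $\delta,\eta>0$ there is $K$ such that $|g|\le K|gw|+\eta|g|^*$ whenever $g,w\in\mathcal P$, $|w|^*\le1$ and $|w|\ge\delta$.*

*Proof.* (a) For homogeneous $F$ of degree $m$ we have $\sum_n|\partial_nF|=m|F|$. We first show, by induction on $q$, that for every $r\ge1$,
$$|P^{r+q}|\,|Q|\le C(p,q,r)\,|P|^q\,|P^rQ|.\tag{2.3}$$
This is clear for $q=0$. For $q\ge1$, the identity
$$P^{r+1}\partial_nQ=P\,\partial_n(P^rQ)-r(\partial_nP)P^rQ$$
gives $\sum_n|P^{r+1}\partial_nQ|\le(2rp+q)|P||P^rQ|$. The induction hypothesis gives
$$|P^{r+q}|\,|\partial_nQ|\le C(p,q-1,r+1)\,|P|^{q-1}|P^{r+1}\partial_nQ|.$$
Summing over $n$ proves (2.3).

Now prove (a) by induction on $p$, the case $p=0$ being trivial. For $p,r\ge1$,
$$rp\,|P^r|=\sum_n|\partial_n(P^r)|=r\sum_n|P^{r-1}\partial_nP|\ge rp\;c(p-1,(r-1)p)\,|P^{r-1}||P|.$$
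Hence $|P^{q+1}|\ge c\,|P|^{q+1}$, with $c>0$ depending only on $p,q$. Together with (2.3) for $r=1$, this proves (a).

(b) Otherwise there are admissible sequences $f_m,g_m$ with $|f_mg_m|\to0$. Pass to a subsequence along which the norms of their homogeneous parts of each degree $p$ converge, say to $\lambda_p$ and $\mu_p$. By (2.1), $\sum\lambda_p\ge\delta$ and $\sum\mu_p\ge\delta$. Let $p,q$ be least with $\lambda_p>0$ and $\mu_q>0$. Applying (a) to the part of $f_mg_m$ of degree $p+q$ gives
$$\liminf|f_mg_m|\ge c(p,q)\lambda_p\mu_q>0,$$
a contradiction.

(c) Assume $|g|^*=1$. If $|g|\le\eta$ there is nothing to prove. Otherwise (b), applied with $\min(\delta,\eta)$, gives $|gw|\ge\delta'\ge\delta'|g|$. ∎

**Lemma 2.2.** *Let $I$ be a set of indices, and let $E$ be the substitution that sets $X_n=0$ for $n\in I$. Suppose that $\delta>0$ and that polynomials $v_n$ $(n\in I)$ satisfy $|v_n|^*\le1$ and $|Ev_n|\ge\delta$. Let $\beta$ be the substitution with $\beta X_n=X_nv_n$ for $n\in I$ that fixes the other variables. Then for every $\varepsilon>0$ there is $K$ such that*
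$$|g|\le K|\beta g|+\varepsilon|g|^*\qquad(g\in\mathcal P).\tag{2.4}$$
*In particular, $\beta$ is injective.*

*Proof.* It suffices to show that $|g_m|^*\le1$ and $|\beta g_m|\to0$ imply $|g_m|\to0$.

Write $g=\sum g_\alpha X^\alpha$, where $\alpha$ is supported in $I$ and $g_\alpha$ involves no variable indexed by $I$. Put $g^{[d]}=\sum_{\deg\alpha=d}g_\alpha X^\alpha$. The map $\beta$ is contractive for $|\cdot|$ and does not lower the degree in the variables indexed by $I$. Moreover,
$$(\beta g^{[d]})^{[d]}=\sum_{\deg\alpha=d}g_\alpha w_\alpha X^\alpha,\qquad w_\alpha=\prod_n(Ev_n)^{\alpha_n}.$$
Therefore
$$\sum_{\deg\alpha=d}|g_\alpha w_\alpha|\le|\beta g|+\sum_{c<d}|g^{[c]}|.$$

We have $|w_\alpha|^*\le1$. By Lemma 2.1(b), $|w_\alpha|$ has a positive lower bound depending only on $d$ and $\delta$. Apply Lemma 2.1(c) to each $g_\alpha$ and sum. For every $\eta>0$ we obtain
$$|g^{[d]}|\le K_{d,\eta}\Big(|\beta g|+\sum_{c<d}|g^{[c]}|\Big)+\eta|g|^*.$$
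By induction on $d$, it follows that $|g_m^{[d]}|\to0$ for every $d$. Since $\sum_{c>d}|g_m^{[c]}|\le2^{-d}$, we conclude that $|g_m|\to0$. ∎

**Lemma 2.3.** *Let $j,d\ge1$ and $0<\kappa\le\frac12$. Let $\beta$ be the substitution*
$$\beta X_0=X_0/2,\qquad\beta X_j=(X_0/2)^d+\kappa X_j$$
*that fixes the other variables. Then $\beta$ is injective and contractive for $|\cdot|^*$, and*
$$|g|\le2^{d^2}|\beta g|+2^{1-d}|g|^*\qquad(g\in\mathcal P).$$

*Proof.* Clearly $\beta$ is invertible and $|\beta X_n|^*\le2$ for all $n$.

Let $\pi$ be the substitution $X_j\mapsto X_0^d$. Let $S$ retain the monomials in which $X_0$ has exponent less than $d^2$. Setting $X_j=0$ in $\beta g$ gives $\pi g$ with $X_0$ replaced by $X_0/2$. Hence $|S\pi g|\le2^{d^2}|\beta g|$.

Write $g=g'+g''$, where $g'$ consists of the terms in which both $X_0$ and $X_j$ have exponent less than $d$. Then $|g''|\le2^{-d}|g|^*$. The map $\pi$ sends distinct monomials of $g'$ to distinct monomials retained by $S$. Thus $|g'|=|S\pi g'|\le|S\pi g|+|g''|$, and the inequality follows. ∎

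## 3. Towers

From now on, polynomials have coefficients in the countable field $\mathbb K=\mathbb Q(\sqrt{-1})$. Let $\mathcal P_+$ be the $\mathbb K$-algebra of such polynomials without constant term.

Consider a finite or infinite chain $R_0\subset R_1\subset\cdots$ of $\mathbb K$-algebras, each with a given isomorphism $\mathcal P_+\to R_i$, $X_n\mapsto X_{n,i}$. These isomorphisms give $R_i$ the norms $|\cdot|_i$ and $|\cdot|_i^*$. Let $R_i[n]$ be the subalgebra generated by $X_{0,i},\dots,X_{n-1,i}$.

We call the chain, together with numbers $M_0=1$ and $M_i\ge2^i$, a *tower* if for all $i\ge1$:

- **(T1)** $|f|_i^*\le|f|_{i-1}$ for $f\in R_{i-1}$;
- **(T2)** $R_{i-1}[n]\subset R_i[n]$ for every $n$.

Since there are no constant terms, (T1) implies
$$|f|_i\le\tfrac12|f|_{i-1}\qquad(f\in R_{i-1}).\tag{3.1}$$
For $k\le j$ and $f\in R_j$, define
$$\|f\|_{k,j}=\inf\Big\{\sum_{i=k}^jM_i|h_i|_i:\ f=\sum_{i=k}^jh_i,\ h_i\in R_i\Big\}.$$
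This is a norm, because $\|f\|_{k,j}\ge|f|_j$.

The next lemma says that subtracting a polynomial whose terms of low degree are small cannot reduce this norm by much.

**Lemma 3.1.** *Let $a,f\in R_j$ and $N\ge\deg a$, with degree and truncation taken in $R_j$. Then*
$$\|a\|_{k,j}\le(1+2^{-N}M_j)\,\|a-f\|_{k,j}+M_j|T_Nf|_j .$$

*Proof.* Let $a-f=\sum_{i=k}^jh_i$ with $h_i\in R_i$, and put $h=\sum_{i=k}^{j-1}h_i$. Applying $T_N$ gives
$$a=\sum_{i=k}^{j-1}h_i+\big[T_Nh_j+T_Nf-(h-T_Nh)\big].$$
By (2.1) and (T1), $|h-T_Nh|_j\le2^{-N}\sum_{i=k}^{j-1}|h_i|_i$. Use the displayed decomposition to estimate $\|a\|_{k,j}$, and take the infimum. ∎

## 4. The construction

### Bookkeeping

Put $I_j=\{j\}$ for even $j\ge0$. Partition the odd positive integers into infinite sets $I_1,I_3,\dots$, ordered by their least elements. The sets $I_j$ then partition $\{0,1,2,\dots\}$, and $\min I_j\ge j$. The variables indexed by $I_j$ will be used at stage $j$.

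A *task* is a quadruple $(k,m,a,b)$ with
$$0\le k\le m,\qquad a,b\in\mathcal P_+,\qquad a\ne0,\qquad|b|\le2^{-k-1}.$$
It is *ready at $j$* if $m<j$ and $a,b$ involve only $X_0,\dots,X_{j-1}$. There are countably many tasks, each is ready at all large $j$, and $(0,0,X_0,0)$ is ready at every $j\ge1$. So we can assign to each $j\ge1$ a task ready at $j$, in such a way that every task is assigned to some odd $j$ and to some even $j$.

Suppose that the tower has been built up to $R_{j-1}$, and let $(k,m,a,b)$ be the task assigned to $j$. Put $k_j=k$. Let $a_j$ be the copy of $a$ in $R_m$, and $b_j$ the copy of $b$ in $R_k$. By (T2) and (3.1),
$$a_j,b_j\in R_{j-1}[j],\qquad|2^ib_j|_i\le\tfrac12\quad(i\ge k_j).\tag{4.1}$$
Define the ball
$$G_j=\big\{x\in R_{j-1}:\ \|x-a_j\|_{k_j,j-1}<\tfrac12\|a_j\|_{k_j,j-1}\big\}.$$
Finally, write $e_n=X_{n,0}$ and $t=e_0$.

**Proposition 4.1.** *There is an infinite tower with the following properties for every $j\ge1$.*

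**(a)** *Let $n\in I_l$. If $l>j$, then $X_{n,j}=2X_{n,j-1}$. If $l<j$, then $X_{n,j}=4X_{n,j-1}$, except that $X_{0,j}=8X_{0,j-1}$ for even $j$.*

**(b)** *If $j$ is odd, there are a rational $\gamma_j\in(0,1]$ and a surjection $n\mapsto x_n$ from $I_j$ onto $G_j$ such that*
$$e_n=b_j+\gamma_jX_{n,j}\,x_n\qquad(n\in I_j).\tag{4.2}$$
*Moreover, each $x_n$ has a decomposition*
$$x_n=a_j+\sum_{i=k_j}^{j-1}h_i,\qquad h_i\in R_i[n],\qquad\sum_iM_i|h_i|_i<\tfrac12\|a_j\|_{k_j,j-1}.\tag{4.3}$$

**(c)** *If $j$ is even, then $\|b_j+ct^d\|_{0,j}\le2$ for some rational $c>0$ and some $d\ge1$.*

**(d)** $\|t\|_{0,j}>\frac12$.

The rest of this section proves the proposition. Start with $R_0=\mathcal P_+$, where $\|t\|_{0,0}=1$. Fix $j\ge1$ and assume that all earlier stages have been completed.

### The key lemma

**Lemma 4.2.** *Let $j$ be odd and $k=k_j$. There is an endomorphism $\rho$ of $R_{j-1}$ such that:*

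- *$\rho$ is the identity on $R_{j-1}[j]$;*
- *$\rho e_n=b_j$ for every $n\in I_j$;*
- *for $k\le i<j$, $\rho$ maps $R_i$ into itself and is contractive for $|\cdot|_i$.*

*In particular, $\rho$ is contractive for $\|\cdot\|_{k,j-1}$.*

*Proof.* We choose the images of the free generators $X_{n,j-1}$ by recursion on $n$. By (T2), the choices up to index $n$ determine $\rho X_{n,i}$ for every $i<j$. We maintain the condition
$$\rho X_{n,i}\in R_i,\qquad|\rho X_{n,i}|_i\le1\qquad(k\le i<j).\tag{$*_n$}$$
If this holds for all indices below $n$, then $\rho$ maps $R_i[n]$ contractively into $R_i$ for $k\le i<j$.

For $n<j$, let $\rho$ fix $X_{n,j-1}$. Then $(*_n)$ holds for these $n$. By (4.1) and (T2), $\rho$ fixes $a_l$ and $b_l$ for all $l\le j$.

Now let $n\ge j$ and $n\in I_l$. By (a), $X_{n,i}=2^ie_n$ for $i<\min(l,j)$. If $l<j$, then $l$ is odd because $n\ne l$, and $X_{n,i}=4^{i-l}X_{n,l}$ for $l\le i<j$. There are four cases.

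*Case 1: $l>j$.* Put $\rho e_n=e_n$. Then every $X_{n,i}$ is fixed.

*Case 2: $l=j$.* Put $\rho e_n=b_j$. Then $\rho X_{n,i}=2^ib_j$, and $(*_n)$ follows from (4.1).

*Case 3: $l<j$ and $k_l\le k$.* Put $\rho X_{n,l}=0$. Then $\rho X_{n,i}=0$ for $i\ge l$. Equation (4.2) at stage $l$ gives $\rho e_n=b_l$. Thus $\rho X_{n,i}=2^ib_l$ for $k\le i<l$. Since $i\ge k\ge k_l$, condition $(*_n)$ follows from (4.1) at stage $l$.

*Case 4: $l<j$ and $k_l>k$.* Consider the decomposition (4.3) of $x_n$ at stage $l$. Its terms satisfy $h_i\in R_i[n]$ and $i\ge k_l>k$. Hence $\rho h_i$ is already defined, lies in $R_i$, and satisfies $|\rho h_i|_i\le|h_i|_i$. Since $\rho a_l=a_l$, we get $\rho x_n\in G_l$. So $\rho x_n=x_{n'}$ for some $n'\in I_l$.

Put $\rho X_{n,l}=X_{n',l}$. By (4.2),
$$\rho e_n=b_l+\gamma_lX_{n',l}\,x_{n'}=e_{n'}.$$
Therefore $\rho X_{n,i}=X_{n',i}$ for all $i<j$, and $(*_n)$ holds. ∎

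### The form of the next embedding

Identify $R_{j-1}$ with $\mathcal P_+$, writing $X_n=X_{n,j-1}$. Put $M=M_{j-1}$ and $b'=2^{j-1}b_j$. By (4.1), $|b'|\le\frac12$, and $b'$ involves no variable indexed by $I_j$. Define a substitution $\tau$ by
$$\tau X_n=\begin{cases}X_n/2,&n\in I_l,\ l>j,\\ X_n/4,&n\in I_l,\ l<j,\\ \tau b'+X_n/4,&n\in I_j.\end{cases}$$
The first two lines determine $\tau b'$. In all cases $|\tau X_n|^*\le1$. The inverse of $\tau$ sends $X_n$ to $2X_n$, $4X_n$ or $4(X_n-b')$, each of norm at most $6$. By (2.2),
$$|\tau f|^*\le|f|,\qquad|T_Nf|\le6^N|\tau f|\quad\text{for all }N.\tag{4.4}$$

Let $\nu=\|t\|_{0,j-1}\in(\frac12,1]$. Choose $\mu\in(\frac12,\nu)$, then $N\ge1$, and then $\varepsilon>0$, so that
$$(1+2^{-N}M)\mu+3\cdot6^NM\varepsilon<\nu.\tag{4.5}$$

We shall choose an injective substitution $\beta$ and a constant $K$ such that:

- $\beta$ is contractive for $|\cdot|^*$;
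- $\beta X_n$ involves only $X_0,\dots,X_n$;
- inequality (2.4) holds for this $\varepsilon$ and $K$.

We then put
$$M_j=\max(2^j,K/\varepsilon).$$
We let $R_j$ be a new copy of $\mathcal P_+$ and identify $f\in R_{j-1}$ with $\beta\tau f\in R_j$. Conditions (T1) and (T2) follow from the first two requirements, (4.4), and the definition of $\tau$.

### Even stages

Choose $d$ with $2^{1-d}\le\varepsilon$, and put $K=2^{d^2}$. This determines $M_j$. Choose a rational $\kappa\in(0,1/M_j]$, and take $\beta$ from Lemma 2.3.

Property (a) holds. In $R_j$ we have
$$2^{j-1}e_j=2^{j-1}b_j+\tfrac14\big((X_{0,j}/2)^d+\kappa X_{j,j}\big).$$
Since $X_{0,j}$ is a positive rational multiple of $t$, there is a rational $c>0$ with
$$b_j+ct^d=e_j-2^{-j-1}\kappa X_{j,j}.$$
The right side has $\|\cdot\|_{0,j}$-norm at most $1+M_j\kappa\le2$. This proves (c).

### Odd stages

For each $x\in G_j$, fix a decomposition of $x-a_j$ witnessing that $x\in G_j$. The set $G_j$ is countable and $I_j$ is infinite. So we can give the elements $x\in G_j$ distinct indices $n\in I_j$, large enough that (4.3) holds with $x_n=x$. For the remaining $n\in I_j$, put $x_n=a_j$. Then (4.3) holds, and $x_n\in R_{j-1}[n]$, for every $n\in I_j$.

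The set $G_j$ is bounded for $|\cdot|$. Choose a rational $\gamma\in(0,1]$ with $\gamma|x|\le1$ on $G_j$. Let $\beta$ fix the variables not indexed by $I_j$. For $n\in I_j$, define recursively
$$v_n=\gamma\,\beta\tau x_n,\qquad\beta X_n=X_nv_n.$$
This makes sense because $\tau x_n$ involves only variables of index below $n$. By induction on $n$, $\beta$ is contractive for $|\cdot|^*$ and
$$|v_n|^*\le\gamma|\tau x_n|^*\le\gamma|x_n|\le1.$$

To apply Lemma 2.2 with $I=I_j$, we need a positive lower bound for $|Ev_n|$. Let $\sigma$ be the substitution that sends $X_n$ to $b'$ for $n\in I_j$ and fixes the other variables. Let $\rho$ be given by Lemma 4.2. Checking on variables shows that
$$E\beta=E,\qquad E\tau=\tau\sigma,\qquad\rho\sigma=\rho .$$

Put $r=\|a_j\|_{k_j,j-1}>0$. Choose $L\ge\deg a_j$ with $2^{-L}M\le\frac12$. Since $\rho$ fixes $a_j$ and is contractive,
$$\|a_j-\rho x_n\|_{k_j,j-1}\le r/2 .$$
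Lemma 3.1 now gives $r\le\frac34r+M|T_L\rho x_n|$. Using (2.2) for $\rho$, and then (4.4), we obtain
$$\frac r{4M}\le|T_L\rho\sigma x_n|\le|T_L\sigma x_n|\le6^L|\tau\sigma x_n|=\frac{6^L}{\gamma}|Ev_n|.$$
This lower bound is independent of $n$. Lemma 2.2 therefore shows that $\beta$ is injective and provides $K$.

Property (a) holds. For $n\in I_j$, the identity
$$\beta\tau X_n=\beta\tau b'+\tfrac\gamma4X_n\,\beta\tau x_n$$
is (4.2) with $\gamma_j=2^{-j-1}\gamma$. This proves (b).

### The norm does not collapse

It remains to prove (d), for either parity of $j$. Suppose that $\|t\|_{0,j}<\mu$. Then $t=h+f$ with $h\in R_{j-1}$, $f\in R_j$ and
$$\|h\|_{0,j-1}+M_j|f|_j<\mu<1.$$
Thus $f=t-h$ lies in $R_{j-1}$. In the coordinates of $R_{j-1}$, it satisfies $|f|\le2$ and $|\beta\tau f|\le1/M_j$. By (2.4) and (4.4),
$$|\tau f|\le K/M_j+2\varepsilon\le3\varepsilon,\qquad|T_Nf|\le3\cdot6^N\varepsilon .$$
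The element $t$ has degree $1$ in $R_{j-1}$. Lemma 3.1 therefore gives
$$\nu\le(1+2^{-N}M)\mu+3\cdot6^NM\varepsilon,$$
contrary to (4.5). Hence $\|t\|_{0,j}\ge\mu>\frac12$. Proposition 4.1 is proved. ∎

## 5. Proof of Theorem A

Let $R=\bigcup_jR_j$. For $k\ge0$ and $f\in R$, put
$$\|f\|_{k,\infty}=\inf\Big\{\sum_{i\ge k}M_i|h_i|_i:\ f=\sum_{i\ge k}h_i\text{ (a finite sum)},\ h_i\in R_i\Big\},$$
and write $\|f\|=\|f\|_{0,\infty}$. Moving the terms with $i<k$ into $R_k$ shows that
$$\|f\|\le\|f\|_{k,\infty}\le M_k\|f\|.\tag{5.1}$$
If $h\in R_i$, $h'\in R_l$ and $i\le l$, then
$$M_l|hh'|_l\le(M_i|h|_i)(M_l|h'|_l).$$
So $\|\cdot\|$ is a submultiplicative seminorm.

Let $A$ be the completion of $R$ modulo the elements of seminorm zero. Scalar multiplication extends from $\mathbb K$ to $\mathbb C$, so $A$ is a commutative complex Banach algebra. We use the same letters for elements of $R$ and their images in $A$. By Proposition 4.1(d), $\|t\|\ge\frac12$, so $A\ne0$. By (5.1), each $\|\cdot\|_{k,\infty}$ induces an equivalent norm on $A$.

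Every element of $R$ can serve as the last entry of a task:
$$\text{for each }b\in R\text{ there is }k\text{ with }b\in R_k\text{ and }|b|_k\le2^{-k-1}.\tag{5.2}$$
Indeed, let $b\in R_m[n]$. For all large $i$, the indices $0,\dots,n-1$ lie in $I_0\cup\dots\cup I_{i-1}$. By (T2) and Proposition 4.1(a), we then have $|b|_i\le\frac14|b|_{i-1}$. Hence $2^i|b|_i\to0$.

**Proof of (1).** Let $0\ne x\in A$ and $b\in R$, and take $k$ from (5.2). Since $R$ is dense and $\|x\|_{k,\infty}>0$, there is $a\in R$ with
$$\|x-a\|_{k,\infty}<r:=\min\big(1,\tfrac12\|a\|_{k,\infty}\big).$$
We have $0\ne a\in R_m$ for some $m\ge k$. So there is an odd $j$ with $k_j=k$, $a_j=a$ and $b_j=b$.

Choose $y\in R$ so close to $x$ that $\|x-y\|\le1/M_j$ and $\|y-a\|_{k,\infty}<r$. Write
$$y-a=\sum_{i\ge k}h_i,\qquad h_i\in R_i,\qquad\sum_{i\ge k}M_i|h_i|_i<r.$$
Since $\|a\|_{k,\infty}\le\|a\|_{k,j-1}$, the element $a+\sum_{i=k}^{j-1}h_i$ belongs to $G_j$. It therefore equals $x_n$ for some $n\in I_j$.

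Put $u=\gamma_jX_{n,j}$. Then $|u|_i\le1$ for $i\ge j$, and $\|u\|\le M_j$. By (4.2),
$$b+ux=e_n+\sum_{i\ge j}uh_i+u(x-y).$$
We have $\|e_n\|\le1$. The sum has norm at most $\sum_{i\ge j}M_i|h_i|_i\le1$. The last term has norm at most $1$. Hence
$$\operatorname{dist}(b,xA)\le3\qquad\text{for every }b\in R.$$
Applying this to large integer multiples of $b$ gives $b\in\overline{xA}$. Thus $\overline{xA}=A$.

**Proof of (2).** Fix $q\ge0$. Let $h_s\in R_{i_s}$ for $1\le s\le n$. Put $w_s=M_{i_s}|h_s|_{i_s}$ and $J=\max(q,i_1,\dots,i_n)$. By (3.1) and $M_i\ge2^i$,
$$|h_s|_J\le2^{-J}w_s\le2^{-q}w_s .$$
Also $\|h_1\cdots h_n\|\le M_J\prod_s|h_s|_J$.

If $J=q$, this is at most $M_q2^{-qn}\prod_sw_s$. Otherwise $J=i_s$ for some $s$, and $M_J|h_s|_J=w_s$. The bound is then $2^{-q(n-1)}\prod_sw_s$, which is again at most $M_q2^{-qn}\prod_sw_s$.

By multilinearity and continuity,
$$\|y_1\cdots y_n\|\le M_q2^{-qn}\|y_1\|\cdots\|y_n\|\qquad(y_1,\dots,y_n\in A).$$
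Take $n$-th roots, let $n\to\infty$, and then let $q\to\infty$.

**Proof of (3).** Let $b\in R$, and let $p$ be a positive integer. By (5.2), $-pb=b_j$ for some even $j$. Proposition 4.1(c) gives $c>0$ and $d\ge1$ with $\|b-(c/p)t^d\|\le2/p$. Since $R$ is dense, (3) follows. ∎

## 6. Banach Lie algebras

**Proof of Theorem B.** Fix a basis $g_1,\dots,g_r$ of $\mathfrak g$. Give $\mathcal L=\mathfrak g\otimes A$ the norm $\|\sum g_i\otimes x_i\|=\sum\|x_i\|$ and the bracket
$$[g\otimes x,h\otimes y]=[g,h]\otimes xy.$$
An $n$-fold iterated bracket of basis vectors has coefficient norm at most $C^n$, with $C$ depending only on the basis. So Theorem A(2) implies that $\mathcal L$ is topologically nilpotent.

Every multilinear identity of $\mathfrak g$ holds in $\mathcal L$, because $A$ is commutative. In characteristic zero, all identities follow from the multilinear ones.

Let $J$ be a closed ideal containing $z=\sum g_i\otimes x_i$, where, say, $x_1\ne0$. Let $w=\operatorname{ad}h_1\cdots\operatorname{ad}h_n$ with $n\ge1$ and $h_s\in\mathfrak g$. Then
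$$\sum_iw(g_i)\otimes cx_i\in J\tag{6.1}$$
whenever $c$ is a product of $n$ elements of $A$. By Theorem A(1), such products are dense, so (6.1) holds for every $c\in A$.

The adjoint representation of $\mathfrak g$ is irreducible. By Burnside's theorem, the operators $w$ span $\operatorname{End}(\mathfrak g)$. Hence $\mathfrak g\otimes x_1A\subset J$, and Theorem A(1) gives $J=\mathcal L$. Finally, the bracket is non-zero because $A^2\ne0$. ∎

This example has the following place in the radical theory of [8].

**Corollary 6.1.** *Every operator $\operatorname{ad}z$ on $\mathcal L$ is quasinilpotent, but $\mathcal L$ has no non-zero commutative subideal and no proper closed subalgebra of finite codimension. Thus the radical $P_V^\circ$ of [8], which extends the classical solvable radical, vanishes on $\mathcal L$, while the Frattini radical of $\mathcal L$ is $\mathcal L$ itself.*

*Proof.* Quasinilpotence follows from topological nilpotence. Taking closures in a subideal chain and using topological simplicity shows that every non-zero subideal is dense. No such subideal is commutative. So $0$ is a primitive ideal in the sense of [8, §6], and $P_V^\circ(\mathcal L)=0$.

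By [8, Theorem 2.5], a Banach Lie algebra with a proper closed subalgebra of finite codimension has a proper closed ideal of finite codimension. The algebra $\mathcal L$ has no such ideal. Hence it has no such subalgebra, which means that it is Frattini-radical. ∎
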